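\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\sZ}{{}^*\Z}
\newcommand{\Csn}{(\C^*)^n}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\newt}{\mathrm{Newt}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\qed}{\hfill$\blacksquare$}
\newcommand{\dia}{\hfill$\diamond$}

\title{A Descartes' Rule for Irreducible Components}
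\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a system of complex Laurent polynomials, in any number of variables,
involving at most $m$ monomials altogether. We consider the irreducible
components of its zero set in the torus that lie in no translate of a proper
subtorus, and prove that their number is bounded in terms of $m$ alone. For a
single polynomial our bound is explicit: apart from monomials and binomials,
there are at most $\frac{8}{3}(m-1)(m-2)$ irreducible factors, counting
multiplicities. Earlier bounds depended on the degree of the polynomial, of the
factors, or of one of the variables. We also give applications to
intersections with torus cosets and to the factorization theorems of Ritt and
Gourin.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Descartes' Rule bounds the number of real roots of a polynomial by a function of
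its number of terms, and Khovanskii's theory of fewnomials \cite{kho} does the
same for the connected components of a real algebraic set. Over $\C$ the
polynomial $x^D-1$ seems to rule out any statement of this kind. Its roots,
however, are translates of a subgroup, and one can ask whether translated
subgroups are the {\bf only} way for a few monomials to produce many
irreducible components. We show that they are, in every dimension and
codimension.

Call a finite family $F$ of elements of $\C[x^{\pm1}_1,\ldots,x^{\pm1}_n]$ an
{\bf $m$-sparse system} if at most $m$ different monomials
$x^v:=x_1^{v_1}\cdots x_n^{v_n}$ occur in it, and let $Z(F)$ be its zero set in
$\Csn$. A {\bf coset} is a translate of a subtorus of $\Csn$. An irreducible
subvariety of $\Csn$ is {\bf free} if it lies in no coset other than $\Csn$,
i.e., if no $x^v$ with $v\in\Z^n\setminus\{0\}$ is constant on it. For
instance, the zero set of an irreducible Laurent polynomial is free exactly when
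the polynomial has at least three terms, or equivalently when its Newton
polytope has dimension at least $2$.

\begin{thm}
\label{thm:main}
For each $m\in\N$ there is a number $B(m)$ such that, for every $n$ and every
$m$-sparse system $F$ in $n$ variables, $Z(F)$ has at most $B(m)$ free
irreducible components. Furthermore, in the hypersurface case, a nonzero Laurent
polynomial with $m$ terms has at most
\[ \tfrac{8}{3}(m-1)(m-2) \]
irreducible factors with three or more terms, counting multiplicities.
\end{thm}

\begin{rem}\rm
Nothing is assumed about the degrees or the coefficients, and $Z(F)$ need not
have the expected dimension. By the Lefschetz principle, $\C$ can be replaced by
any algebraically closed field of characteristic $0$. Our proof for general
systems uses an ultraproduct and does {\bf not} give an explicit value for
$B(m)$. \dia
\end{rem}

\begin{ex}\rm
It is not enough to discard the components that {\bf are} cosets: the system
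$(1+x_1+x_2,\;x_3^D-1)$ defines $D$ curves, none of which is a coset. The
restriction on the characteristic is also necessary. Over a field containing
$\mathbb{F}_q$, the polynomial
$x_1^q+x_2^q-x_1-x_2=\prod_{c\in\mathbb{F}_q}(x_1+x_2-c)$ has four terms and
$q-1$ trinomial factors. \dia
\end{ex}

\begin{ex}\rm
\label{ex:lower}
Let $m\geq3$ and $D:=2m-5$. Writing $x_1=s+t$ and $x_2=-st$, we get
\[ \prod_{\zeta^D=1}(1-\zeta x_1-\zeta^2x_2)=1-(s^D+t^D)-x_2^D . \]
Since $s^D+t^D$ is a linear combination of the $(D+1)/2$ monomials
$x_1^{D-2j}x_2^j$, this polynomial has at most $m$ terms and $2m-5$ trinomial
factors. (These polynomials are well known from D'Angelo's work on sphere maps;
see \cite{dkr}.) Using copies of the case $m=5$ in disjoint pairs of variables,
we also see that $B(4k+1)\geq5^k$. So when $n$ is unrestricted, the bound for
systems cannot be polynomial in $m$. \dia
\end{ex}

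To the best of our knowledge, no bound depending only on $m$ was previously
available, even for one polynomial in two variables. Ritt \cite{ritt} and Gourin
\cite{gourin} bounded the number of factors of $f(x_1^{d_1},\ldots,x_n^{d_n})$,
for an irreducible $f$ with at least three terms, by a function of $\deg f$. The
work on lacunary factorization that follows Lenstra \cite{lenstra} is concerned
with factors of {\bf small degree} \cite{aks,cgkps,grenet}, and the recent bound
of Chuyoon and Shpilka on the number of factors \cite[thm.\ 1.8]{cs} involves
the individual degree. The closest results come from the toric Bertini theorem
of Zannier \cite{zannier10} and of Fuchs, Mantova and Zannier \cite{fmz}. From
it, Amoroso and Sombra \cite{as} deduced that for a {\bf fixed} Laurent
polynomial $H$, the number of irreducible factors of
$H(t^{a_1},\ldots,t^{a_n},z)$ over $\C(t)$ is bounded independently of the
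$a_i$. There the degree in $z$ is fixed. They left open, as conjectures, the
extensions of their theorems to arbitrary monomial substitutions and to higher
codimension. We do not prove those conjectures, which also predict the shape of
the components, but theorem \ref{thm:main} settles the counting problem in both
settings, uniformly in the coefficients.

Our two bounds have different proofs. For hypersurfaces we apply the inequality
of Brownawell--Masser and Voloch \cite{bm,voloch} on the curve defined by a
factor, an idea that Zannier \cite{zannier07} and Fuchs and Zannier \cite{fz}
used for composite functions. This gives a gap principle like those of
\cite{cgkps,grenet}, with a threshold that is linear in the degree of the
factor, and we combine it with an induction that halves the number of terms. For
systems we show that every free component accounts for a definite share of a
suitable B\'ezout number. Here we use the differential argument of Ax \cite{ax}.
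Combining Ax's theorem with compactness is a familiar device (see, e.g.,
\cite{zilber}), and nonstandard fewnomials are discussed in \cite{fmz},
following a suggestion of Fornasiero. What we add is to run Ax's argument over
the field generated by {\bf all} polynomials, sparse or not, whose degree has a
prescribed order of magnitude.

The two results on curves behind the general case are stated next. Consequences
of theorem \ref{thm:main}, and some questions that it leaves open, appear in
section \ref{sec:conn}.

\subsection{The Degree of a Free Curve}
\label{sec:curves}

\begin{dfn}\rm
The {\bf degree} of a curve in $\Csn$ is the degree of its closure in $\C^n$. We
write $\newt(g)$ for the Newton polytope of $g$, $\Delta$ for the convex hull of
$0,e_1,\ldots,e_n\in\R^n$, and $\cM$ for mixed volume, scaled so that
$\cM(\Delta,\ldots,\Delta)=1$. For an $(n-1)$-tuple $g=(g_1,\ldots,g_{n-1})$ of
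nonzero Laurent polynomials we set
\[ b(g):=\cM(\newt(g_1),\ldots,\newt(g_{n-1}),\Delta). \tag*{$\diamond$} \]
\end{dfn}

Cutting with a general affine hyperplane and applying Bernstein's bound on
isolated roots \cite{bernstein}, we see that the degrees of the one-dimensional
components of $Z(g)$ add up to at most $b(g)$. For free curves defined by few
monomials, there is an inequality in the opposite direction.

\begin{thm}
\label{thm:curve}
For all $m\geq1$ and $n\geq2$ there is an integer $C=C(m,n)$ with the following
property. To any $m$-sparse system $F$ in $n$ variables one can attach a list of
at most $C$ tuples $g=(g_1,\ldots,g_{n-1})$, each $g_k$ being a nonzero Laurent
polynomial with at most $C$ terms, such that for every one-dimensional free
component $Y$ of $Z(F)$ there is a $g$ in the list satisfying
\[ Y \text{ is a component of } Z(g) \qquad\text{and}\qquad \deg Y\geq b(g)/C. \]
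\end{thm}

The point is that one short list serves all the curves at once. For a single
curve, and without any sparsity, such a converse to B\'ezout's theorem is known.
We will use it in the following form.

\medskip
\noindent
{\bf The Chardin--Philippon Theorem} \cite{cp} (see also
\cite[sec.\ 5]{walsh}). {\it For each $n\geq2$ there is a constant $\kappa_n$
such that every irreducible curve $Y\subset\C^n$ is an irreducible component of
the common zero set of $n-1$ polynomials $G_1,\ldots,G_{n-1}$ with
$\deg G_1\cdots\deg G_{n-1}\leq\kappa_n\deg Y$.} \qed

\medskip
Section \ref{sec:hyp} treats the hypersurface case of theorem \ref{thm:main},
which needs neither of these results. Section \ref{sec:gen} deduces the general
case from theorem \ref{thm:curve}, whose proof occupies section \ref{sec:curve}.

\section{The Hypersurface Case of Theorem \ref{thm:main}}
\label{sec:hyp}

In this section $L$ is an algebraically closed field of characteristic $0$. For
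a nonzero $g\in L[x^{\pm1},y^{\pm1}]$, let $w(g)$ be the difference between the
largest and the smallest exponent of $y$ in $g$. For a rational function $u$ on
an irreducible curve, let $h(u)$ be its number of poles on the smooth projective
model, counting multiplicities.

\begin{lemma}
\label{lemma:gap}
Let $g\in L[x^{\pm1},y^{\pm1}]$ be irreducible, with a two-dimensional Newton
polygon. Suppose that $j$ distinct monomials are linearly dependent on the curve
$g=0$, while no proper subset of them is. Then their $y$-exponents lie in an
interval of length $(j-1)(j-2)\,w(g)$.
\end{lemma}

\noindent
{\bf Proof:} Let $\Pi:=\newt(g)$, let $\gamma$ be the genus of the smooth
projective model of the curve, and let $S$ be the set of zeros and poles of $x$
and $y$ on this model. We use two standard facts. First, $h(x^ay^b)$ is the
length of the image of $\Pi$ under $(p_1,p_2)\mapsto bp_1-ap_2$. (A monomial
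change of variables reduces this to $h(x)=w(g)$.) Second, $\gamma$ is at most
the number of interior lattice points of $\Pi$, by Baker's inequality (see
\cite{beelen}), and $\#S$ is at most the number of boundary lattice points. By
Pick's formula we thus have $2\gamma-2+\#S\leq2\,\mathrm{Area}(\Pi)$.

By the first fact no nontrivial monomial is constant on the curve, so $j\geq3$.
Scale our monomials by nonzero constants to get functions with
$u_1+\cdots+u_j=0$. Put $N:=\binom{j-1}{2}$ and
$H:=-\sum_{P}\min_i\ord_Pu_i$. We recall the argument of \cite{bm,voloch}. The
Wronskian of any $j-1$ of the $u_i$ with respect to a local parameter $t$,
multiplied by $(dt)^N$, is a nonzero meromorphic $N$-fold differential. Up to
sign, it depends neither on $t$ nor on which $u_i$ is omitted. It has no poles
outside $S$, and at $P\in S$ its order is at least
$\sum_i\ord_Pu_i-\min_i\ord_Pu_i-N$. Summing over $P$ gives
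$N(2\gamma-2)\geq H-N\#S$, and so
\[ H\leq(j-1)(j-2)\,\mathrm{Area}(\Pi). \]

Now let $z=x^ay^b$ be a quotient of two of our monomials, with $b>0$. Then
$0<h(z)\leq H$. By the first fact, $\Pi$ lies in a parallelogram of area
$w(g)h(z)/b$. Hence $h(z)\leq(j-1)(j-2)\,w(g)\,h(z)/b$, and we cancel $h(z)$.
\qed

\medskip
\noindent
{\bf Proof of the Hypersurface Case of Theorem \ref{thm:main}:} Let $f$ have $m$
terms. We must count its irreducible factors with Newton polytope of dimension
at least $2$, so we can assume $n\geq2$.

We first reduce to two variables. Since $\mathrm{SL}_n(\Z)$ is Zariski dense in
$\mathrm{SL}_n$, a monomial change of variables lets us assume that each of
these polytopes has a two-dimensional projection to the first two coordinates.
Let $L$ be the algebraic closure of $\C(x_3,\ldots,x_n)$. By Gauss' lemma, each
of our factors stays irreducible as a polynomial in $x_1,x_2$ over
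$\C(x_3,\ldots,x_n)$. Its irreducible factors over $L$ are therefore conjugate.
So their Newton polygons are translates of one another, and must be
two-dimensional. The number of terms of $f$ does not increase when we pass to
$L$.

It thus suffices to treat $f\in L[x^{\pm1},y^{\pm1}]$. After one more monomial
change of variables, the terms of $f$ have distinct $y$-exponents
$b_1<\cdots<b_m$. For the rest of the proof, ``factor'' means an irreducible
factor with a two-dimensional Newton polygon. We use induction on $m$. There are
no factors if $m\leq2$, so let $m\geq3$.

For real $d>0$, call an interval of indices $[p,q]$ with $p<q$ {\bf $d$-short}
if
\[ b_q-b_p\leq(q-p)(q-p-1)\,d, \]
and call a gap $[i,i+1]$ {\bf $d$-bridged} if it lies in some $d$-short
interval. Given a gap, write $f=f_-+f_+$, where $f_-$ consists of the first $i$
terms. We claim:
\begin{quote}
$(\star)$ If $g$ is a factor, $g^e\,|\,f$, and the gap $[i,i+1]$ is not
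$w(g)$-bridged, then $g^e$ divides both $f_-$ and $f_+$.
\end{quote}
Indeed, every linear relation among the monomials of $f$ on the curve $g=0$ is a
combination of minimal ones. By lemma \ref{lemma:gap}, the indices in a minimal
relation span a $w(g)$-short interval, so they all lie on one side of our gap.
Now let $\theta:=y\,\partial/\partial y$. For $0\leq s<e$ the polynomial
$\theta^sf$ is divisible by $g$ and involves only monomials of $f$. Hence $g$
divides $\theta^sf_-$ and $\theta^sf_+$. Since $w(g)>0$ and the characteristic
is $0$, we have $g\nmid\theta g$, and $(\star)$ follows.

Let $d_0>0$ be the least $d$ for which all the gaps are $d$-bridged. (It exists
because $[1,m]$ is $d$-short for large $d$.) Take a minimal family of
$d_0$-short intervals $[p,q]$ covering all the gaps. By minimality no gap is
covered more than twice, so $\sum(q-p)\leq2(m-1)$ and
\[ w(f)=b_m-b_1\leq\sum(q-p)(q-p-1)\,d_0\leq2(m-1)(m-2)\,d_0. \]
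As $w$ is additive on products, there are at most $2(m-1)(m-2)$ factors with
$w(g)\geq d_0$, counting multiplicities.

If there are other factors, let $d<d_0$ be the largest value of $w$ among them.
Some gap is not $d$-bridged. By $(\star)$, the product of all these other
factors, with their multiplicities, divides both of the corresponding
polynomials $f_-$ and $f_+$. One of the two has $j\leq m/2$ terms, and then
$(j-1)(j-2)\leq\frac14(m-1)(m-2)$. By induction, the total number of factors is
at most $\left(2+\frac83\cdot\frac14\right)(m-1)(m-2)=\frac83(m-1)(m-2)$. \qed

\section{The General Case of Theorem \ref{thm:main}}
\label{sec:gen}

\noindent
{\bf Proof of the General Case of Theorem \ref{thm:main}:} The differences of
the exponent vectors of $F$ span a space of dimension $n'\leq m-1$. After
dividing by a monomial and making a monomial change of variables, $F$ involves
only $x_1,\ldots,x_{n'}$. Every component of $Z(F)$ then has the form
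$Y\times(\C^*)^{n-n'}$, and it is free exactly when $Y$ is. So it suffices to
find a bound depending on $m$ and $n$. We can also assume $n\geq2$ and
$Z(F)\neq\Csn$, since otherwise there is at most one free component. Note that
points are never free.

Consider first the one-dimensional free components, and let $g$ belong to the
list in theorem \ref{thm:curve}. The one-dimensional components of $Z(g)$ have
total degree at most $b(g)$, so at most $C$ of them have degree $\geq b(g)/C$.
Hence $Z(F)$ has at most $C(m,n)^2$ one-dimensional free components.

Now let $2\leq r\leq n-1$. Append $r-1$ polynomials of degree $1$ to $F$, to get
an $(m+n+1)$-sparse system $F'$. Let $Y$ be an $r$-dimensional free component of
$Z(F)$. If the new polynomials are general then, by Bertini's theorem,
$Y\cap Z(F')$ is an irreducible curve lying in no other component of $Z(F)$. It
is therefore a component of $Z(F')$, and different $Y$ give different curves.
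For each $v\neq0$, the differential of $x^v$ is nonzero at a general point of
$Y$, so $x^v$ is nonconstant on a general such curve. There are only countably
many $v$, so we can choose the new polynomials to make all these curves free.
Thus $Z(F)$ has at most $C(m+n+1,n)^2$ free components of dimension $r$. Summing
over $r$ finishes the proof. \qed

\medskip
The restriction of an $m$-sparse system to a coset is again $m$-sparse in
monomial coordinates on that coset. So we also obtain a statement about the
components that are not free.

\begin{cor}
\label{cor:coset}
Let $F$ be an $m$-sparse system and let $T\subseteq\Csn$ be any coset. Then at
most $B(m)$ irreducible components of $Z(F)\cap T$ lie in no smaller coset. In
particular, at most $B(m)$ components of $Z(F)$ have $T$ as the smallest coset
containing them. \qed
\end{cor}

\section{Proving Theorem \ref{thm:curve}}
\label{sec:curve}

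Write $|v|:=\max_i|v_i|$, and for a Laurent polynomial $G$ let $|G|$ be the
maximum of $|v|$ over its exponent vectors. On any irreducible curve
$Y\subset\Csn$, comparing pole divisors gives
\begin{equation}
\label{eq:h}
h(x_i)\leq\deg Y\leq h(x_1)+\cdots+h(x_n) \qquad\text{and}\qquad
h(G|_Y)\leq2n\,|G|\deg Y.
\end{equation}
Our first lemma says that after an isogeny, the last estimate is sharp for
monomials, up to a constant factor.

\begin{lemma}
\label{lemma:balance}
Let $Y\subset\Csn$ be a free curve. Then there are an injective linear map
$\iota:\Z^n\to\Z^n$ and a component $\tY$ of the preimage of $Y$ under the
isogeny $x^v=y^{\iota(v)}$ such that, on $\tY$,
\[ h(y^v)\geq\tfrac1n\,|v|\deg\tY \qquad\text{for all } v\in\Z^n. \]
\end{lemma}

\noindent
{\bf Proof:} For $v\in\R^n$ put
$\|v\|:=\frac12\sum_P\left|\sum_iv_i\,\ord_Px_i\right|$, where $P$ runs over the
smooth projective model of $Y$. For $v\in\Z^n$ this is $h(x^v)$. Since $Y$ is
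free, $\|\cdot\|$ is a norm, and its unit ball is a polytope with rational
vertices. Choose vertices $a_1,\ldots,a_n$ maximizing $|\det(a_1,\ldots,a_n)|$.
By Cramer's rule, if $v=\sum t_ia_i$ then $|t_i|\leq\|v\|$ for all $i$. Set
$\iota(v):=M\cdot(t_1,\ldots,t_n)$, where $M$ is a positive integer clearing all
denominators.

Let $\tY$ be any component of the preimage of $Y$, and let $e$ be its degree
over $Y$. Then $h(y^v)=e\|\iota^{-1}(v)\|$ for $v\in\iota(\Z^n)$, and hence for
all $v\in\Z^n$ by homogeneity. So $h(y^v)\geq\frac eM|v|$ and
$h(y_i)=\frac eM$. By (\ref{eq:h}) we have $\deg\tY\leq ne/M$, and the lemma
follows. \qed

\medskip
Next we set up the ultraproducts.

\begin{dfn}\rm
\label{dfn:ultra}
Fix a nonprincipal ultrafilter on $\N$. ``Almost all $\nu$'' refers to this
ultrafilter. Let $\sZ\subset\K\subset\cR$ be the ultrapowers of
$\Z\subset\C\subset\C[x_1^{\pm1},\ldots,x_n^{\pm1}]$, so that $\K$ is an
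algebraically closed field. For $a,b\in\sZ$ we write $a=O(b)$ if $|a|\leq cb$
for some {\bf ordinary} integer $c$. Each $\gamma\in\sZ^n$ gives a monomial
$x^\gamma\in\cR$. For a subgroup $\Gamma\subset\sZ^n$, the {\bf finite}
$\K$-linear combinations of the $x^\gamma$ with $\gamma\in\Gamma$ form a copy of
the group algebra $\K[\Gamma]$ inside $\cR$. The commuting derivations
$\theta_i:=x_i\,\partial/\partial x_i$ act on $\cR$.

Given a sequence $Y=(Y_\nu)$ of irreducible curves in $\Csn$, let $E$ be the
ultraproduct of their function fields, let $G\mapsto\overline G$ be the
restriction map $\cR\to E$, and put
$\nabla G:=(\overline{\theta_1G},\ldots,\overline{\theta_nG})\in E^n$. \dia
\end{dfn}

Choosing a nonzero $\C$-derivation of each $\C(Y_\nu)$ gives a derivation $D$ of
$E$ with kernel $\K$. By the chain rule,
\begin{equation}
\label{eq:chain}
D\overline G=\lambda\cdot\nabla G, \qquad\text{where }
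\lambda:=(D\overline x_1/\overline x_1,\ldots,D\overline x_n/\overline x_n)\neq0.
\end{equation}
In particular, the vectors $\nabla G$ with $\overline G=0$ span a space of
dimension at most $n-1$.

Now let $A\subseteq\cR$ be a $\K$-subalgebra stable under all the $\theta_i$,
and let $K\subseteq E$ be the fraction field of $\overline A$. Let
$\gamma_1,\ldots,\gamma_q\in\sZ^n$ and $u_k:=\overline{x^{\gamma_k}}$. Form the
Laurent polynomial ring $S:=A[U_1^{\pm1},\ldots,U_q^{\pm1}]$, and extend
$\theta_i$ to $S$ by $\theta_iU_k:=\gamma_{k,i}U_k$. The map $S\to\cR$ given by
$U_k\mapsto x^{\gamma_k}$ commutes with the $\theta_i$, and through it we define
$\overline P$ and $\nabla P$ for $P\in S$. The $A$-linear derivations
$\partial_k:=U_k\,\partial/\partial U_k$ of $S$ commute with the $\theta_i$. Put
\[ J:=\{P\in S \; | \; \overline P=0\} \qquad\text{and}\qquad
\omega(P):=(\overline{\partial_1P},\ldots,\overline{\partial_qP})\in E^q. \]
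The image of $J$ generates the ideal of relations among $u_1,\ldots,u_q$ over
$K$. So by the Jacobian criterion,
\begin{equation}
\label{eq:jac}
\dim_E\mathrm{Span}\,\omega(J)=q-\trdeg_KK(u_1,\ldots,u_q).
\end{equation}
The following lemma adapts the argument of \cite{ax}. Note that $K$ need
{\bf not} be stable under $D$.

\begin{lemma}
\label{lemma:ax}
Suppose that no product $u_1^{e_1}\cdots u_q^{e_q}$ with
$e\in\Z^q\setminus\{0\}$ is algebraic over $K$. Then for any
$P_1,\ldots,P_s\in J$, every $E$-linear relation among
$\nabla P_1,\ldots,\nabla P_s$ also holds among
$\omega(P_1),\ldots,\omega(P_s)$.
\end{lemma}

\noindent
{\bf Proof:} The entries of the $\nabla P_j$ lie in $\overline S$, so it is
enough to consider relations $\sum\overline a_j\nabla P_j=0$ with $a_j\in S$.
For $P:=\sum a_jP_j\in J$ we then have $\nabla P=0$ and
$\omega(P)=\sum\overline a_j\,\omega(P_j)$. So put
\[ J':=\{P\in J \; | \; \theta_1P,\ldots,\theta_nP\in J\}
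\qquad\text{and}\qquad V:=\mathrm{Span}_E\,\omega(J'). \]
We must show that $V=0$.

We first show that $V$ is stable under applying $D$ to each coordinate. By
(\ref{eq:chain}), $\lambda$ is orthogonal to $\nabla J$, and this is a linear
condition with coefficients in $\overline S$. So we can write
$\lambda=\sum_t\varepsilon_t\,\overline{\mu_t}$, where $\varepsilon_t\in E$,
$\mu_t\in S^n$, and each $\overline{\mu_t}$ is orthogonal to $\nabla J$. Let
$P\in J'$ and put $Q_t:=\sum_i\mu_{t,i}\,\theta_iP\in J$. Since every
$\theta_iP$ lies in $J$, the product rule gives
\[ \overline{\theta_jQ_t}=\overline{\mu_t}\cdot\nabla(\theta_jP)=0
\qquad\text{and}\qquad
\overline{\partial_kQ_t}=\overline{\mu_t}\cdot\nabla(\partial_kP). \]
The first identity says that $Q_t\in J'$. The second, together with
(\ref{eq:chain}), says that $D\,\omega(P)=\sum_t\varepsilon_t\,\omega(Q_t)$. So
$V$ is indeed stable.

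Suppose $V\neq0$. Take a nonzero $c\in V$ with as few nonzero entries as
possible, scaled so that one entry is $1$. Then $Dc\in V$ has fewer nonzero
entries, so $Dc=0$ and $c\in\K^q\subseteq K^q$. For $P\in J$, differentiating
$\overline P=0$ gives $\sum_k\overline{\partial_kP}\;du_k/u_k=0$ in the module of
differentials $\Omega_{E/K}$. Hence $\sum_kc_k\,du_k/u_k=0$. Write
$c=\sum_jc'_je^{(j)}$, where the $c'_j\in K$ are linearly independent over $\Q$
and $e^{(j)}\in\Z^q\setminus\{0\}$. With $z_j:=u^{e^{(j)}}$ we obtain
\[ \sum_jc'_j\,dz_j/z_j=0 \quad\text{in }\Omega_{E/K}. \]
By a lemma of Ax and Rosenlicht \cite[prop.\ 4]{ros}, valid for any extension
$E/K$ of fields of characteristic $0$, such a relation with $\Q$-linearly
independent coefficients in $K$ forces every $z_j$ to be algebraic over $K$.
This contradicts our hypothesis. \qed

\medskip
Our last lemma converts the equations of Chardin and Philippon into equations of
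comparable degrees with independent gradients. It uses repeated differentiation
along a variety, as is customary in zero estimates. For a positive
$\rho\in\sZ$ put
\[ \cR_\rho:=\{G\in\cR \; | \; |G|=O(\rho)\}. \]
This is a $\K$-subalgebra of $\cR$, stable under the $\theta_i$. Let
$I_\rho:=\{G\in\cR_\rho \; | \; \overline G=0\}$ and
$r(\rho):=\dim_E\mathrm{Span}\,\nabla I_\rho$.

\begin{lemma}
\label{lemma:rank}
For any sequence $Y$ of irreducible curves in $\Csn$, there are elements
$1\leq\rho_1\leq\cdots\leq\rho_{n-1}$ of $\sZ$ such that
$\rho_1\cdots\rho_{n-1}=O(\deg Y)$ and $r(\rho_k)\geq k$ for all $k$.
\end{lemma}

\noindent
{\bf Proof:} Apply the Chardin--Philippon Theorem to the closure of each
$Y_\nu$. This gives $G_1,\ldots,G_{n-1}\in\cR$ whose degrees
$\rho_1\leq\cdots\leq\rho_{n-1}$ have product at most $\kappa_n\deg Y$. Let
$(\cO_\nu,\fm_\nu)$ be the local ring of $\Csn$ along $Y_\nu$, which is regular
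of dimension $n-1$. Let $\ell_\nu$ be the length of
$\cO_\nu/(G_{1,\nu},\ldots,G_{n-1,\nu})$. After cutting with a general
hyperplane, B\'ezout's bound on isolated roots gives
$\ell_\nu\deg Y_\nu\leq\prod_k\deg G_{k,\nu}$. So $\ell_\nu\leq\kappa_n$.

Fix $k$, write $\rho:=\rho_k$ and $r:=r(\rho)$, and suppose $r<k$. Choose
$H_1,\ldots,H_r\in I_\rho$ with independent gradients. We may assume that the
minor formed from $\theta_1,\ldots,\theta_r$ is nonzero in $E$. For $i>r$, let
$\xi_i(G)$ be the Jacobian determinant of $(H_1,\ldots,H_r,G)$ with respect to
$(\theta_1,\ldots,\theta_r,\theta_i)$. Each $\xi_i$ is a derivation of
$\cR_\rho$ that kills $H_1,\ldots,H_r$, and $\xi_i(I_\rho)\subseteq I_\rho$ by
the definition of $r$. For almost all $\nu$, near a general point of $Y_\nu$,
the equations $H_{1,\nu}=\cdots=H_{r,\nu}=0$ define a smooth variety $W_\nu$
containing $Y_\nu$, and the $\xi_{i,\nu}$ form a basis of its tangent vector
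fields.

We claim that for each $j\in\N$ and each $G\in I_\rho$,
\[ G_\nu\in(H_{1,\nu},\ldots,H_{r,\nu})+\fm_\nu^j
\quad\text{for almost all }\nu. \]
In other words, $G_\nu|_{W_\nu}$ vanishes to order at least $j$ along $Y_\nu$.
This is clear for $j=1$. If it holds for $j$, then it applies to all the
$\xi_i(G)$. In characteristic $0$, a function on $W_\nu$ that vanishes on
$Y_\nu$, and whose first derivatives all vanish there to order at least $j$,
vanishes to order at least $j+1$. The claim follows by induction.

The claim applies to $G_1,\ldots,G_k$. So for each $j$ and almost all $\nu$, the
number $\ell_\nu$ is at least the length of $\cO'_\nu/\fm_\nu^j\cO'_\nu$, where
\[ \cO'_\nu:=\cO_\nu/(H_{1,\nu},\ldots,H_{r,\nu},G_{k+1,\nu},\ldots,
G_{n-1,\nu}). \]
Since $\dim\cO'_\nu\geq k-r\geq1$, that length is at least $j$. Taking
$j>\kappa_n$ gives a contradiction. \qed

\medskip
\noindent
{\bf Proof of Theorem \ref{thm:curve}:} Suppose the theorem fails for some $m$
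and $n$. For each $\nu$ choose an $m$-sparse system $F_\nu$ that admits no list
with $C=\nu$. Only the linear span of $F_\nu$ matters, so we can assume that
$F_\nu$ consists of $m$ polynomials. Its exponent vectors, padded to exactly $m$
if necessary, define $m$ elements of $\sZ^n$. These generate a group
$\Gamma\cong\Z^l$, and the $F_\nu$ define a finite subset $F$ of $\K[\Gamma]$.

Fix a basis $\gamma_1,\ldots,\gamma_l$ of $\Gamma$, so that
$\K[\Gamma]=\K[U_1^{\pm1},\ldots,U_l^{\pm1}]$. Call elements of a prime ideal
$\fp\subset\K[\Gamma]$ {\bf independent at $\fp$} if their gradients with
respect to the $U_k$ are linearly independent over the residue field of $\fp$.
This does not depend on the basis.

Consider all pairs consisting of a minimal prime $\fp$ over $(F)$ and a chain of
subgroups $\Gamma_1\subseteq\cdots\subseteq\Gamma_{n-1}\subseteq\Gamma$. For
each pair where it is possible, choose a tuple $g=(g_1,\ldots,g_{n-1})$ that is
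independent at $\fp$ and has $g_k\in\fp\cap\K[\Gamma_k]$ for all $k$. There are
only {\bf countably} many pairs. So we can enumerate the chosen tuples as
$g^{(1)},g^{(2)},\ldots$, and fix for each of them a representing sequence
$(g^{(j)}_\nu)_\nu$ of tuples with a bounded number of terms.

For each $\nu$, list those of $g^{(1)}_\nu,\ldots,g^{(\nu)}_\nu$ whose entries
are nonzero and have at most $\nu$ terms. By the choice of $F_\nu$, there is a
one-dimensional free component $Y_\nu$ of $Z(F_\nu)$ for which no tuple in this
list satisfies the conclusion of the theorem with $C=\nu$. Let $Y:=(Y_\nu)$. To
reach a contradiction, it now suffices to prove the following.
\begin{center}
{\bf For one of the chosen tuples $g$, we have $b(g)=O(\deg Y)$, and\\
$Y_\nu$ is a component of $Z(g_\nu)$ for almost all $\nu$.}
\end{center}

\noindent
{\it Step 1: The prime.} Let $\fp$ be the kernel of $\K[\Gamma]\to E$. It
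contains $F$. We apply lemma \ref{lemma:ax} with $A=\K$ and the basis
$\gamma_1,\ldots,\gamma_l$, so that $J=\fp$. Its hypothesis holds because the
$Y_\nu$ are free and $\K$ is algebraically closed. We conclude:
\begin{quote}
$(\star\star)$ If $g_1,\ldots,g_s\in\fp$ are independent at $\fp$, then
$\nabla g_1,\ldots,\nabla g_s$ are linearly independent.
\end{quote}
By (\ref{eq:jac}) we can take $s$ to be the height $\hgt\fp$. So
$\hgt\fp\leq n-1$, by (\ref{eq:chain}).

Conversely, let $\fp'$ be any prime with $F\subseteq\fp'\subseteq\fp$. A finite
set of generators of $\fp'$ gives a sequence of algebraic sets
$X_\nu\subseteq(\C^*)^l$. For equations of bounded degree, having a given pure
codimension is a constructible condition on the coefficients. So $X_\nu$ has
pure codimension $\hgt\fp'$ for almost all $\nu$. The preimage of $X_\nu$ under
$x\mapsto(x^{\gamma_{1,\nu}},\ldots,x^{\gamma_{l,\nu}})$ contains $Y_\nu$ and is
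contained in $Z(F_\nu)$, again for almost all $\nu$. It therefore has $Y_\nu$ as
a component. Since $(\C^*)^l$ is smooth, every component of this preimage has
codimension at most $\hgt\fp'$. Thus $\hgt\fp'\geq n-1$. It follows that $\fp$
is a {\bf minimal} prime over $(F)$, and that $\hgt\fp=n-1$.

\medskip
\noindent
{\it Step 2: The chain.} Apply lemma \ref{lemma:balance} to each $Y_\nu$, to get
sequences $\iota$ and $\tY$. In this step we use the notation of definition
\ref{dfn:ultra} for $\tY$ and the variables $y$, embedding $\K[\Gamma]$ by
$x^\gamma\mapsto y^{\iota(\gamma)}$. Since $\tY_\nu$ maps onto $Y_\nu$, the
kernel of restriction is still $\fp$. Let $\rho_1,\ldots,\rho_{n-1}$ be given by
lemma \ref{lemma:rank} for $\tY$, and put
\[ \Gamma_k:=\{\gamma\in\Gamma \; | \; |\iota(\gamma)|=O(\rho_k)\}
\qquad\text{and}\qquad \fp_k:=\fp\cap\K[\Gamma_k]. \]
We will show that $\hgt\fp_k\geq k$.

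The quotient $\Gamma/\Gamma_k$ is torsion-free, so $\Gamma_k$ has a complement
in $\Gamma$, with basis $\delta_1,\ldots,\delta_q$, say. We apply lemma
\ref{lemma:ax} with $A=\cR_{\rho_k}$ and the exponents
$\iota(\delta_1),\ldots,\iota(\delta_q)$. To check its hypothesis, note that by
(\ref{eq:h}) every $z\in K$ has $h(z)=O(\rho_k\deg\tY)$. The same holds for
every $z\in E$ that is algebraic over $K$, because a root of a monic polynomial
has no more poles than all the coefficients together. On the other hand, a
nontrivial product of powers of $u_1,\ldots,u_q$ is the restriction of
$y^{\iota(\gamma)}$ for some $\gamma\in\Gamma\setminus\Gamma_k$. By lemma
\ref{lemma:balance} it has at least $\frac1n|\iota(\gamma)|\deg\tY$ poles, and
this is not $O(\rho_k\deg\tY)$. So the hypothesis holds.

Let $c:=q-\trdeg_KK(u_1,\ldots,u_q)$. By (\ref{eq:jac}) there are $c$ elements
of $J$ whose vectors $\omega$ are independent. By lemma \ref{lemma:rank} there
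are $k$ elements of $I_{\rho_k}\subseteq J$ whose vectors $\nabla$ are
independent, and these elements have $\omega=0$. By lemma \ref{lemma:ax}, a
linear relation among the vectors $\nabla$ of all $c+k$ elements cannot involve
the first $c$ of them, so it is trivial. Hence $c+k\leq n-1$, by
(\ref{eq:chain}).

Finally, $K$ contains the fraction field $K_0$ of $\K[\Gamma_k]/\fp_k$. Over
$\K$, the field $K_0$ has transcendence degree $l-q-\hgt\fp_k$, and
$K_0(u_1,\ldots,u_q)$ has transcendence degree $l-\hgt\fp$. Therefore
\[ n-1-k\;\geq\;c\;\geq\;q-\trdeg_{K_0}K_0(u_1,\ldots,u_q)
\;=\;\hgt\fp-\hgt\fp_k\;=\;n-1-\hgt\fp_k, \]
which gives $\hgt\fp_k\geq k$.

\medskip
\noindent
{\it Step 3: The tuple.} Since $\Gamma_k$ is a direct summand of $\Gamma$, the
Jacobian criterion shows that $\fp_k$ contains $k$ elements that are independent
at $\fp$. So we can successively pick an element from each of
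$\fp_1,\ldots,\fp_{n-1}$ while keeping independence. This means that a tuple $g$
was indeed chosen for the prime $\fp$ and the chain $(\Gamma_k)$. By
$(\star\star)$, for almost all $\nu$ the $n-1$ polynomials $g_{k,\nu}$ vanish on
$Y_\nu$ and have independent gradients at a general point of it. Hence $Y_\nu$
is a component of $Z(g_\nu)$.

It remains to estimate $b(g)$. Put $N:=|\det\iota|$. The map $\tY\to Y$ has
degree at most $N$, so $x_i=y^{\iota(e_i)}$ has at most $N\deg Y$ poles on
$\tY$. By lemma \ref{lemma:balance},
\[ \sigma:=\max_i|\iota(e_i)|\leq nN\deg Y/\deg\tY. \]
The polytope $\iota(\Delta)$ lies in $[-\sigma,\sigma]^n$, and
$\iota(\newt(g_k))$ lies in a cube of side $O(\rho_k)$ because
$g_k\in\K[\Gamma_k]$. Mixed volume is monotone and multilinear, and applying
$\iota$ multiplies it by $N$. So, by lemma \ref{lemma:rank},
\[ N\,b(g)=O(\rho_1\cdots\rho_{n-1}\,\sigma)=O(\sigma\deg\tY)=O(N\deg Y). \]
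Thus $b(g)=O(\deg Y)$, which is the contradiction we needed. \qed

\section{Connections to Bertini Theorems and Exponential Sums}
\label{sec:conn}

A toric Bertini theorem asserts that a fixed variety stays irreducible when it
is restricted to a coset. This requires a hypothesis on the variety, and it
holds only for suitably general subtori \cite{zannier10,fmz,as}. Corollary
\ref{cor:coset} has a weaker conclusion, but it allows no exceptions.

\begin{cor}
\label{cor:bertini}
Let $X\subseteq\Csn$ be defined by polynomials of degree at most $d$, and let
$T$ be any coset. Then at most $B\!\left(\binom{n+d}{n}\right)$ irreducible
components of $X\cap T$ lie in no smaller coset. \qed
\end{cor}

The explicit part of theorem \ref{thm:main} also lets us replace the degree by
the number of terms in the theorems of Ritt and Gourin. Recall that an
{\bf exponential sum} is a function $\sum_{j=1}^mc_je^{\alpha_jz}$ with
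$c_j,\alpha_j\in\C$. Ritt \cite{ritt} showed that every nonzero exponential sum
is the product of a unit, finitely many polynomials in a single exponential
each, and finitely many {\bf irreducible} exponential sums.

\begin{cor}
\label{cor:ritt}
Let $m\geq3$.
\begin{itemize}
\item[{\bf (a)}] If $f$ is an irreducible Laurent polynomial with $m$ terms,
then for all positive integers $d_1,\ldots,d_n$ the polynomial
$f(x_1^{d_1},\ldots,x_n^{d_n})$ has at most $\frac83(m-1)(m-2)$ irreducible
factors.
\item[{\bf (b)}] An exponential sum with $m$ terms has at most
$\frac83(m-1)(m-2)$ irreducible factors in Ritt's factorization, counting
multiplicities.
\end{itemize}
\end{cor}

\noindent
{\bf Proof:} In (a), the zero set of each factor maps onto the free hypersurface
$Z(f)$ under an isogeny, so it is free. In (b), the frequencies of all the
factors generate a lattice, and a basis of this lattice turns the factorization
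into one of Laurent polynomials. An irreducible exponential sum becomes an
irreducible Laurent polynomial. It cannot be a binomial, since every exponential
binomial is a difference of two squares. In both cases we conclude by theorem
\ref{thm:main}. \qed

\medskip
Two quantitative questions remain. For hypersurfaces, the true maximum lies
between $2m-5$ and $\frac83(m-1)(m-2)$. The quadratic growth enters our proof
only through lemma \ref{lemma:gap}, so a version of that lemma with a bound
linear in $j$ would give a bound linear in $m$. For systems, example
\ref{ex:lower} shows that $B(m)$ grows at least exponentially, but it uses more
and more variables. We do not know whether the number of free components is
bounded by a polynomial in $m$ for each fixed $n$, even for curves in
$(\C^*)^3$.

\small
\begin{thebibliography}{99}

\bibitem{as} F.~Amoroso and M.~Sombra, {\it Factorization of bivariate sparse
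polynomials}, Acta Arith.\ 191 (2019), 361--381.

\bibitem{aks} M.~Avenda\~no, T.~Krick and M.~Sombra, {\it Factoring bivariate
sparse (lacunary) polynomials}, J.\ Complexity 23 (2007), 193--216.

\bibitem{ax} J.~Ax, {\it On Schanuel's conjectures}, Ann.\ of Math.\ 93 (1971),
252--268.

\bibitem{beelen} P.~Beelen, {\it A generalization of Baker's theorem}, Finite
Fields Appl.\ 15 (2009), 558--568.

\bibitem{bernstein} D.~N.~Bernstein, {\it The number of roots of a system of
equations}, Funct.\ Anal.\ Appl.\ 9 (1975), 183--185.

\bibitem{bm} W.~D.~Brownawell and D.~W.~Masser, {\it Vanishing sums in function
fields}, Math.\ Proc.\ Cambridge Philos.\ Soc.\ 100 (1986), 427--434.

\bibitem{cp} M.~Chardin and P.~Philippon, {\it R\'egularit\'e et interpolation},
J.\ Algebraic Geom.\ 8 (1999), 471--481; erratum, ibid.\ 11 (2002), 599--600.

\bibitem{cgkps} A.~Chattopadhyay, B.~Grenet, P.~Koiran, N.~Portier and
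Y.~Strozecki, {\it Computing the multilinear factors of lacunary polynomials
without heights}, arXiv:1311.5694.

\bibitem{cs} A.~Chuyoon and A.~Shpilka, {\it On factorization of sparse
polynomials of bounded individual degree}, arXiv:2603.07589.

\bibitem{dkr} J.~P.~D'Angelo, \v{S}.~Kos and E.~Riehl, {\it A sharp bound for
the degree of proper monomial mappings between balls}, J.\ Geom.\ Anal.\ 13
(2003), 581--593.

\bibitem{fmz} C.~Fuchs, V.~Mantova and U.~Zannier, {\it On fewnomials, integral
points, and a toric version of Bertini's theorem}, J.\ Amer.\ Math.\ Soc.\ 31
(2018), 107--134.

\bibitem{fz} C.~Fuchs and U.~Zannier, {\it Composite rational functions
expressible with few terms}, J.\ Eur.\ Math.\ Soc.\ 14 (2012), 175--208.

\bibitem{gourin} E.~Gourin, {\it On irreducible polynomials in several variables
which become reducible when the variables are replaced by powers of themselves},
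Trans.\ Amer.\ Math.\ Soc.\ 32 (1930), 485--501.

\bibitem{grenet} B.~Grenet, {\it Bounded-degree factors of lacunary multivariate
polynomials}, J.\ Symbolic Comput.\ 75 (2016), 171--192.

\bibitem{kho} A.~G.~Khovanskii, {\it Fewnomials}, Transl.\ Math.\ Monogr.\ 88,
Amer.\ Math.\ Soc., 1991.

\bibitem{lenstra} H.~W.~Lenstra, Jr., {\it On the factorization of lacunary
polynomials}, in: Number Theory in Progress, vol.~1, de Gruyter, 1999, 277--291.

\bibitem{ritt} J.~F.~Ritt, {\it A factorization theory for functions
$\sum_{i=1}^na_ie^{\alpha_ix}$}, Trans.\ Amer.\ Math.\ Soc.\ 29 (1927),
584--596.

\bibitem{ros} M.~Rosenlicht, {\it On Liouville's theory of elementary
functions}, Pacific J.\ Math.\ 65 (1976), 485--492.

\bibitem{voloch} J.~F.~Voloch, {\it Diagonal equations over function fields},
Bol.\ Soc.\ Brasil.\ Mat.\ 16 (1985), 29--39.

\bibitem{walsh} M.~N.~Walsh, {\it The polynomial method over varieties},
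Invent.\ Math.\ 222 (2020), 469--512.

\bibitem{zannier07} U.~Zannier, {\it On the number of terms of a composite
polynomial}, Acta Arith.\ 127 (2007), 157--167.

\bibitem{zannier10} U.~Zannier, {\it Hilbert irreducibility above algebraic
groups}, Duke Math.\ J.\ 153 (2010), 397--425.

\bibitem{zilber} B.~Zilber, {\it Exponential sums equations and the Schanuel
conjecture}, J.\ London Math.\ Soc.\ 65 (2002), 27--44.

\end{thebibliography}
\end{document}
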